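\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Qbar}{\overline{\QQ}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\PGL}{PGL}
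\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sum}{sum}

\begin{document}

\title[Undecidability of the isomorphism problem]
{The isomorphism problem of projective schemes is undecidable in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two projective varieties over
$\Qbar$ are isomorphic. This answers a question of Totaro. Undecidability
holds already for normal rational surfaces. Together with a theorem of
Yasuda, this shows that the problem for projective schemes of dimension
$n\ge1$ is decidable exactly when $n=1$. We also prove undecidability for
smooth projective rational varieties of each dimension at least three, and
for smooth quasi-projective rational surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the following question. Is there an algorithm
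that takes defining equations of two projective schemes over $\Qbar$ and
tells whether the schemes are isomorphic? The question was raised by Totaro
in 2007, and by Arapura in 2010; see \cite{Poo11,Poo14,Yas}.

The earlier results on it that we know of are all affirmative. Extending the
cases of smooth curves (see \cite{BGGP}) and of varieties of general type
(Totaro; see \cite[Rem.\ 12.3]{Poo14}), Yasuda \cite{Yas} gave algorithms for:
\begin{enumerate}
\item projective schemes of dimension one, and reduced quasi-projective
schemes of dimension one;
\item smooth projective varieties whose canonical or anti-canonical sheaf is
big;
\item K3 surfaces having only finitely many automorphisms.
\end{enumerate}
Alp\"oge and Lawrence \cite[Th.\ 7.11]{AL} gave an algorithm that decides
isomorphism of abelian varieties over a number field.

We show that the answer to the general question is negative.

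\begin{thm}\label{thm:main}
The isomorphism problem over $\Qbar$ is undecidable in each of the following
classes:
\begin{enumerate}
\item Normal projective rational surfaces with log canonical singularities
(Theorem \ref{thm:normal}).
\item Smooth quasi-projective rational surfaces (Theorem \ref{thm:open}).
\item Smooth projective rational varieties of dimension $n$, for any fixed
$n\ge3$ (Theorem \ref{thm:smooth}).
\end{enumerate}
More precisely, each class contains one variety $X$ such that the halting
problem reduces to deciding whether a given member of the class is isomorphic
to $X$.
\end{thm}

Combined with \cite[Section 7]{Yas}, this settles the problem in every
dimension.

\begin{cor}
Let $n\ge1$. The isomorphism problem for projective $\Qbar$-schemes of
dimension $n$ is decidable if and only if $n=1$. The same holds for normal
projective varieties, and for smooth quasi-projective varieties.
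\end{cor}

Isomorphism of projective schemes is semi-decidable \cite[Section 3]{Yas}, so
it is exactly as hard as the halting problem.

\begin{rem}
If one asks for smoothness and projectivity at the same time, then Theorem
\ref{thm:main} leaves one dimension open. We do not settle the case of smooth
projective surfaces; see Problem \ref{prob:surfaces}.
\end{rem}

The proof goes as follows. Mihailova \cite{Mih} turned the word problem of a
finitely presented group into the membership problem for a finitely generated
subgroup of a product of two free groups. Such a product embeds in
$\PGL_2(\QQ)\times\PGL_2(\QQ)$. We realize \emph{every} finitely generated
subgroup of $\PGL_2(\Qbar)\times\PGL_2(\Qbar)$ on a rational surface with six
nodes, as the group by which the automorphisms of the surface act on the
exceptional curves over two of the nodes (Theorem \ref{thm:realize}). There
are two tasks. One is to construct many involutions with prescribed action on
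these curves. The other is to show that they generate all automorphisms. For
the second task we impose a symmetry by the Klein four-group, which makes each
involution act as a single reflection on the invariant part of the Picard
group. Blowing up one point on each of the two curves then converts the
membership problem into an isomorphism problem.

Two geometric ideas are taken from earlier work. Blanc \cite{Bla} observed
that any number of birational involutions fixing a plane cubic pointwise can
be made biregular simultaneously, because their base points lie on the cubic.
Lesieutre \cite{Les} used the action of automorphisms on an invariant rational
curve, followed by blowups, to obtain a discrete automorphism group that is
not finitely generated; Dinh and Oguiso \cite{DO} did so for surfaces. Yasuda
\cite[Section 11]{Yas} remarked that these examples might point toward
undecidability.

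Some neighboring problems were known to be undecidable. Poonen \cite{Poo11}
proved this for the existence of an automorphism sending a given point into a
given subvariety, and Kanel'-Belov and Chilikov \cite{KC} for the existence of
an embedding of one variety into another. Those proofs rest on Hilbert's tenth
problem, which we do not use.

The paper is arranged as follows. Section \ref{sec:prelim} fixes conventions
and recalls Mihailova's subgroup. Section \ref{sec:quadrics} introduces
quadrics with a Klein four-group action and their involutions. In Section
\ref{sec:elementary}, we conjugate these involutions by elementary
transformations to prescribe their action over the nodes. In Section
\ref{sec:surface}, we choose the points to be blown up. In Section
\ref{sec:aut}, we determine the automorphisms of the resulting surface.
Sections \ref{sec:two} and \ref{sec:higher} deduce Theorem \ref{thm:main}.

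\section{Preliminaries}\label{sec:prelim}

The ground field is $k=\Qbar$. As in \cite{Yas}, a projective scheme is given
by homogeneous equations, and a quasi-projective one by equations for its
closure and its boundary.

By the theorem of Novikov and Boone, there is a finitely presented group
\[
G=\langle a_1,\dots,a_q\mid w_1,\dots,w_l\rangle
\]
such that the halting problem reduces to deciding whether a given word is
trivial in $G$; see \cite[Ch.\ 12]{Rot}. Let $\FF$ be the free group on
$a_1,\dots,a_q$. We fix an embedding $\FF\subset\PGL_2(\QQ)$, which exists
because $\mathrm{PSL}_2(\ZZ)$ contains free groups of every finite rank.

\begin{lem}[Mihailova \cite{Mih}]\label{lem:mih}
Let $\cM_G\subset\FF\times\FF$ be generated by the elements $(a_i,a_i)$ and
$(1,w_j)$. Then $(1,w)\in\cM_G$ if and only if $w$ is trivial in $G$.
\end{lem}

\begin{proof}
The two entries of any element of $\cM_G$ have the same image in $G$.
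Conversely, $\cM_G$ contains $(1,uw_ju^{-1})$ for all $u\in\FF$ and all $j$.
\end{proof}

We fix an elliptic curve $E$ over $k$ with $j(E)\ne0,1728$, so that every
automorphism of the curve $E$ has the form $p\mapsto\pm p+c$. The group
\[
T=E[2]=\{0,\tau_1,\tau_2,\tau_3\}
\]
acts on $E$ by translations. Let $\rho\colon E\to E'=E/T$ be the quotient map.
Since $\rho^*$ is surjective on $\Pic^0$, every invertible sheaf on $E$ of
degree divisible by $4$ is a pullback from $E'$.

Put $V=E(k)\otimes\QQ$, and identify it with $E'(k)\otimes\QQ$ by $\rho$.
Adding up the points of a divisor gives a linear map
$\Sum\colon\Pic(E)\otimes\QQ\to V$. If $O$ is the $T$-orbit of $p$, then
$\Sum(O)=4p$.

\section{Quadrics with a Klein four-group action}\label{sec:quadrics}

\subsection{A normal form}

An invertible sheaf $L$ of degree two on $E$ defines a double cover
$\pi_L\colon E\to\PP_L\cong\PP^1$, with covering involution $\iota_L$. Its
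ramification divisor $R_L$ is a single $T$-orbit and belongs to $|L^2|$.

Translation by $T$ preserves the class of $L$, so $T$ acts on $\PP_L$. The
action is faithful, since $\iota_L$ is not a translation. Each $\tau_a$ has
two fixed points on $\PP_L$, which the other two involutions exchange. We call
these six points, and the fibers over them, \emph{special}. The fiber of
$\pi_L$ over a fixed point of $\tau_a$ has the form $\{p,p+\tau_a\}$. Hence
$\pi_L$ is unramified there, and the two special fibers belonging to $\tau_a$
make up one $T$-orbit. We denote its image by $o_a\in E'$. The points
$o_1,o_2,o_3$ are distinct and depend on $L$.

Let $M\not\cong L$ be another invertible sheaf of degree two. Put
\[
Q(L,M)=\PP_L\times\PP_M,
\]
with the diagonal action of $T$. We identify it with $Q(M,L)$. The map
$(\pi_L,\pi_M)$ is birational onto a curve of bidegree $(2,2)$, which has
arithmetic genus one. Thus it embeds $E$ as an anti-canonical curve.

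Fix $a\in\{1,2,3\}$. Choose coordinates $x$ on $\PP_L$ and $y$ on $\PP_M$ such
that $\tau_a$ acts by $(x,y)\mapsto(-x,-y)$ and another element of $T$ acts by
$(x,y)\mapsto(1/x,1/y)$.

\begin{lem}\label{lem:form}
The curve $E$ has an equation
\[
\varphi=\alpha(x^2y^2+1)+\beta(x^2+y^2)+\gamma xy=0,\qquad \alpha\beta\ne0.
\]
If $\Sum(L)\ne\Sum(M)$ in $V$, then $\alpha^2\ne\beta^2$.
\end{lem}

\begin{proof}
Let $\varphi$ be an equation of $E$. Translations preserve the residue of
$dx\wedge dy/\varphi$, so $T$ preserves this form. Thus
$\varphi(-x,-y)=\varphi=x^2y^2\varphi(1/x,1/y)$, which gives the stated shape.
As $T$ acts freely on $E$, neither $(0,0)$ nor $(0,\infty)$ lies on $E$. Hence
$\alpha\beta\ne0$.

If $\alpha=\pm\beta$, then $(x,y)\mapsto(\pm1/x,y)$ preserves $E$ and
restricts to $\iota_M$. Then $\iota_M^*L\cong L$, and so
$2\Sum(M)-\Sum(L)=\Sum(L)$.
\end{proof}

\subsection{Nodal curves and shears}

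Let $Q=Q(L,M)$. The element $\tau_a$ has four fixed points on $Q$, forming the
$T$-orbits of $(0,0)$ and $(0,\infty)$. It acts by $-1$ on their tangent
spaces. So $Q/T$ has six nodes, two for each $a$. Let $C_a$ and $C_a'$ be the
corresponding $(-2)$-curves on the minimal resolution. We call them the
\emph{nodal curves}. They are the projectivized tangent spaces of $Q$ at
$(0,0)$ and $(0,\infty)$, with coordinates
\[
u=y/x\quad\text{and}\quad u'=y^{-1}/x.
\]

\begin{defn}
The \emph{shear groups} $U_L,U_M\subset\Aut(C_a)\times\Aut(C'_a)$ of $Q$
consist of the following maps, for $\epsilon\in k$:
\begin{align*}
U_L&\colon\ (u,u')\mapsto(u+\alpha\epsilon,\ u'-\beta\epsilon),\\
U_M&\colon\ (1/u,1/u')\mapsto(1/u+\alpha\epsilon,\ 1/u'-\beta\epsilon).
\end{align*}
We let $I_a(Q)$ be the variety of involutions of $C_a\sqcup C'_a$ that
exchange the two components.
\end{defn}

The definition is symmetric in $L$ and $M$. Indeed, $\varphi$ is symmetric in
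$x$ and $y$, and $T$ carries the slope $x^{-1}/y$ at $(\infty,0)$ to the slope
$1/u'$ at $(0,\infty)$. The variety $I_a(Q)\cong\Iso(C_a,C_a')$ is irreducible
of dimension three, and $\Aut(C_a)\times\Aut(C'_a)$ acts on it transitively by
conjugation.

\begin{lem}\label{lem:generate}
If $\Sum(L)\ne\Sum(M)$, then no non-empty proper closed subset of $I_a(Q)$ is
stable under both $U_L$ and $U_M$.
\end{lem}

\begin{proof}
Let $\mathbf e,\mathbf f,\mathbf h$ be the standard basis of
$\mathfrak{sl}_2$. The Lie algebra of the stabilizer of a stable closed subset
contains $(\alpha\mathbf e,-\beta\mathbf e)$ and
$(\alpha\mathbf f,-\beta\mathbf f)$. Taking brackets, it contains
$(\alpha^2\mathbf h,\beta^2\mathbf h)$,
$(\alpha^3\mathbf e,-\beta^3\mathbf e)$ and
$(\alpha^3\mathbf f,-\beta^3\mathbf f)$. Since $\alpha\beta\neq0$ and
$\alpha^2\ne\beta^2$, it is all of $\mathfrak{sl}_2\times\mathfrak{sl}_2$. The
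stabilizer therefore acts transitively.
\end{proof}

\subsection{The involution attached to a ruling}

A general fiber of $Q\to\PP_L$ has a unique involution fixing its two points
on $E$. These involutions define a birational involution $\sigma_L$ of $Q$,
which commutes with $T$. It is the analogue of the cubic involutions used in
\cite{Bla}.

\begin{lem}\label{lem:involution}
\begin{enumerate}
\item The map $\sigma_L$ is biregular on $\Bl_{R_L}Q$. It fixes the strict
transform of $E$ pointwise, and exchanges the two components of each of the
four singular fibers over $\PP_L$.
\item For each $a$, it induces an element of $I_a(Q)$ fixed by $U_L$.
\end{enumerate}
\end{lem}

\begin{proof}
The map is biregular away from the fibers over the branch points of $\pi_L$.
Near such a fiber, we can choose a local parameter $z$ on the base and a fiber
coordinate $\eta$ in which $E$ is $\eta^2=z$. Then $\sigma_L$ is
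$\eta\mapsto z/\eta$, and (1) follows.

Write $\varphi=\varphi_2y^2+\varphi_1y+\varphi_0$ with $\varphi_i\in k[x]$.
Then $\sigma_L$ is
\[
y\mapsto-\frac{\varphi_1y+2\varphi_0}{2\varphi_2y+\varphi_1}.
\]
It sends $(0,0)$ to $(0,\infty)$, and induces the map $C_a\to C_a'$ given by
$u'=-(\beta u+\gamma/2)/\alpha$. This map commutes with $U_L$.
\end{proof}

\section{Elementary transformations}\label{sec:elementary}

\subsection{Changing one ruling}

Let $L,M,M'$ have degree two, with $M,M'\not\cong L$, and write $\pi=\pi_L$.
Since $H^0(M\otimes L^{-1})=0$, we have $\pi_*M=H^0(M)\otimes\cO$. A point of
$Q(L,M)$ over $b\in\PP_L$ is therefore a non-zero linear form $\ell$, up to
scalars, on the fiber of $\pi_*M$ at $b$. The points of $E$ correspond to the
evaluation forms. The same holds for $M'$.

Let $s$ be a non-zero section of the sheaf
\[
N=L^{14}\otimes M\otimes M'^{-1}
\]
of degree $28$, and let $B$ be its divisor. Multiplication by $s$ gives a map
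$\pi_*M'\to(\pi_*M)(14)$. The rule $\ell\mapsto\ell\circ s$ defines a
birational map
\[
\Phi_B\colon Q(L,M)\dashrightarrow Q(L,M')
\]
over $\PP_L$. It is an isomorphism over $\PP_L\setminus\pi(B)$ and restricts
to the identity of $E$. It depends only on $B$, so it is $T$-equivariant when
$B$ is $T$-invariant.

\begin{lem}\label{lem:link}
If $B+\iota_L(B)$ is reduced, then $\Phi_B$ induces an isomorphism
$\Bl_BQ(L,M)\cong\Bl_{\iota_L(B)}Q(L,M')$.
\end{lem}

\begin{proof}
Let $p\in B$, and let $z$ be a local parameter at $\pi(p)$. Over the completed
local ring, $\pi_*M$ and $\pi_*M'$ split into summands belonging to $p$ and
$\iota_L(p)$. In suitable bases of the summands, $\Phi_B$ is
$(\lambda_1:\lambda_2)\mapsto(z\lambda_1:\lambda_2)$. This map blows up
$p=(1:0)$ and contracts the old fiber to $\iota_L(p)=(0:1)$.
\end{proof}

Write $N=\rho^*N'$, where $N'$ has degree $7$. Let $s\in H^0(E',N')$ be
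non-zero at $o_1,o_2,o_3$, and let $B$ be the divisor of $\rho^*s$. Then
$\Phi_B$ is equivariant and is an isomorphism near the special fibers. So it
induces an isomorphism $\theta_a(s)$ from the curve $C_a\sqcup C'_a$ of
$Q(L,M)$ to that of $Q(L,M')$. Fix one such section $s_0$. Let $U_L$ and
$U'_L$ be the shear groups belonging to $L$ on the two quadrics.

\begin{lem}\label{lem:shear}
The map $\theta_a(s)$ depends only on the $1$-jet of $s$ at $o_a$, up to
scalars. As this jet runs over all jets with non-zero value, $\theta_a(s)$
runs over the set $\theta_a(s_0)U_L$, and this set equals $U'_L\theta_a(s_0)$.
\end{lem}

\begin{proof}
All jets occur, since $\deg N'=7$. The $T$-invariant function $h=s/s_0$ on $E$
is a unit above $x=0$. Let $\Psi_h$ and $\Psi'_h$ be the birational self-maps
$\ell\mapsto\ell\circ h$ of $Q(L,M)$ and $Q(L,M')$. If $B_0$ is the divisor of
$\rho^*s_0$, then
\[
\Phi_B=\Phi_{B_0}\circ\Psi_h=\Psi'_h\circ\Phi_{B_0}.
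\]

At the two points of $E$ above $x=0$, the function $y$ takes the distinct
values $\pm\sqrt{-\alpha/\beta}$. So $1,y$ is a basis of $\pi_*\cO_E$ near
$x=0$. Write $h=h_0(x)+h_1(x)y$. Invariance under $\tau_a$ says that $h_0$ is
even and $h_1$ is odd. After rescaling,
\[
h\equiv1+\delta xy\pmod{x^2}.
\]
The number $\delta\in k$ parametrizes the $1$-jets with non-zero value, up to
scalars. The equation of $E$ gives $xy^2\equiv-(\alpha/\beta)x$, hence
$hy\equiv y-(\delta\alpha/\beta)x$ modulo $x^2$.

The point of the quadric with second coordinate $Y$ is the form with
$\ell(1)=1$ and $\ell(y)=Y$. Therefore, modulo $x^2$, the map $\Psi_h$ is
\[
Y\mapsto\frac{\ell(hy)}{\ell(h)}
=\frac{Y-(\delta\alpha/\beta)x}{1+\delta xY}.
\]
It induces $(u,u')\mapsto(u-\delta\alpha/\beta,\ u'+\delta)$, which is the
element of $U_L$ with $\epsilon=-\delta/\beta$. The same computation applies
to $\Psi'_h$.
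\end{proof}

\subsection{Involutions with prescribed action on nodal curves}

Let $L_0,\dots,L_4$ be invertible sheaves of degree two whose sums are
distinct in $V$. Put $Q_j=Q(L_j,L_{j+1})$ for $0\le j\le3$. Divisors
\begin{equation}\label{eq:B}
B_j\in|L_j^{14}\otimes L_{j-1}\otimes L_{j+1}^{-1}|\qquad(j=1,2,3)
\end{equation}
give maps $\Phi_{B_j}\colon Q_{j-1}\dashrightarrow Q_j$ over $\PP_{L_j}$. Let
$\Phi\colon Q_0\dashrightarrow Q_3$ be their composite, and put
\[
\sigma(B_1,B_2,B_3)=\Phi^{-1}\circ\sigma_{L_4}\circ\Phi .
\]
We call a linear system on $E'$ \emph{good} if it has no base point and its
morphism is birational onto the image.

\begin{prop}\label{prop:prescribe}
There is a dense open subset $\Omega\subset I_1(Q_0)\times I_2(Q_0)$ with the
following property. For each $\zeta\in\Omega$, there are good linear systems
$\fd_1,\fd_2,\fd_3$ of degree $7$ on $E'$, whose pullbacks lie in the systems
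\eqref{eq:B}, such that $\sigma(B_1,B_2,B_3)$ induces $\zeta$ whenever each
$B_j\in\rho^*\fd_j$ is disjoint from the special fibers of $\pi_{L_j}$.
\end{prop}

\begin{proof}
Fix $a\in\{1,2\}$. We define irreducible closed subsets $J_j\subset I_a(Q_j)$
by descending induction. Let $J_3$ be the point induced by $\sigma_{L_4}$. Let
$J_{j-1}$ be the closure of the set of all $\theta^{-1}z\theta$, where
$z\in J_j$ and $\theta$ runs over the maps $\theta_a(s)$ for the step
$Q_{j-1}\dashrightarrow Q_j$.

Each $J_j$ is stable under the shear group $U_{L_{j+1}}$ of $Q_j$. This
follows from Lemma \ref{lem:involution} for $j=3$, and from Lemma
\ref{lem:shear} for $j<3$. By Lemma \ref{lem:shear} again, $J_{j-1}$ is
isomorphic to the closure of $U_{L_j}\cdot J_j$ in $I_a(Q_j)$. If
$J_j\ne I_a(Q_j)$, then this closure is strictly larger than $J_j$ by Lemma
\ref{lem:generate}, and $\dim J_{j-1}>\dim J_j$. After three steps we get
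$J_0=I_a(Q_0)$.

The elements of $I_a(Q_0)$ obtained by choosing one jet in each step thus form
a dense constructible set. Let $\Omega$ be the product, for $a=1,2$, of dense
open subsets of these sets.

Given $\zeta\in\Omega$, choose jets producing it. In the $j$-th step, let
$\fd_j\subset|N'|$ consist of the divisors of sections whose $1$-jets at $o_1$
and $o_2$ are multiples of the chosen ones. As $\deg N'=7$, the two jets can
be prescribed independently, so $o_1$ and $o_2$ are not base points. Moreover
$\fd_j$ contains $2o_1+2o_2+|N'(-2o_1-2o_2)|$, and $N'(-2o_1-2o_2)$ is very
ample. Hence $\fd_j$ is good. The last assertion follows from Lemma
\ref{lem:shear}.
\end{proof}

\section{A surface attached to a finitely generated group}\label{sec:surface}

\subsection{Divisors with independent points}

The field $k$ is countable, so we cannot use very general points. The next
lemma is the substitute.

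\begin{lem}\label{lem:independent}
Let $\fd$ be a good linear system of degree $d$ on $E'$, and let $V'\subset V$
be a finite-dimensional subspace. Then $\fd$ has a reduced member
$b_1+\dots+b_d$ such that, for $c_1,\dots,c_d\in\QQ$,
\[
\sum c_ib_i\in V'\quad\Longrightarrow\quad c_1=\dots=c_d.
\]
In particular, $V$ has infinite dimension.
\end{lem}

\begin{proof}
Choose a number field $K$ over which $E'$ and $\fd$ are defined, and such that
$V'\subset E'(K)\otimes\QQ$. By Northcott's theorem, only finitely many
torsion points of $E'$ have degree at most $d^2$ over $K$. Let $\eta\ne0$ be
one of them. The points $b$ and $b+\eta$ impose two conditions on $\fd$ for
all but finitely many $b$, and at least one condition for every $b$. So the
members containing two points with difference $\eta$ lie in a proper closed
subset of $\fd$.

The monodromy group of a general hyperplane section of an integral projective
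curve in characteristic zero is the full symmetric group
\cite[Ch.\ III, \S1]{ACGH}. By Hilbert's irreducibility theorem
\cite[Ch.\ 3]{Ser}, the reduced $K$-rational members of $\fd$ on whose points
$\mathrm{Gal}(k/K)$ acts as the full symmetric group are Zariski dense. Choose
one outside the closed subsets above. Then $b_i-b_j$ is not torsion for
$i\ne j$.

Suppose that $\sum c_ib_i\in V'$. This element is Galois invariant. Applying a
Galois automorphism that induces the transposition of $b_i$ and $b_j$, we get
$(c_i-c_j)(b_i-b_j)=0$ in $V$. Hence $c_i=c_j$.
\end{proof}

\subsection{The construction}

Let $\cM\subset\PGL_2(k)\times\PGL_2(k)$ be a subgroup generated by
$\mu_0=1,\mu_1,\dots,\mu_m$.

Choose invertible sheaves $L_0,L_1$ and $L_{ij}$ ($0\le i\le m$, $j=2,3,4$) of
degree two whose sums are linearly independent. These sums span a subspace
$V_0\subset V$ of dimension $2+3(m+1)$. Put $L_{i0}=L_0$, $L_{i1}=L_1$ and
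$Q=Q(L_0,L_1)$. Let $H$ denote the class $\cO(1,1)$ on $Q$ and its pullbacks.
Identify the nodal curves $C_1$ and $C_2$ of $Q$ with $\PP^1$.

For each $i$, Proposition \ref{prop:prescribe} applied to
$L_{i0},\dots,L_{i4}$ gives a dense open subset
\[
\Omega_i\subset\Iso(C_1,C'_1)\times\Iso(C_2,C'_2).
\]
Choose $\kappa\in\bigcap_i\Omega_i\mu_i^{-1}$. Let $\fd_{ij}$ ($j=1,2,3$) be
the linear systems attached to $\kappa\mu_i\in\Omega_i$. We choose divisors
$B_{ij}\in\rho^*\fd_{ij}$ one after another by Lemma \ref{lem:independent},
each time taking $V'$ to be the span of $V_0$ and all points chosen before.
Put
\[
R_i=R_{L_{i4}},\qquad\Sigma_0=\sum_{i,j}B_{ij}+\sum_iR_i,\qquad
\sigma_i=\sigma(B_{i1},B_{i2},B_{i3}).
\]

We add one more divisor. Let $r$ be a large integer, to be specified below.
The sheaf $\cO_E(rH-\Sigma_0)$ is the pullback of a very ample sheaf on $E'$.
Applying Lemma \ref{lem:independent} in the same way to its complete linear
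system, we obtain a $T$-invariant divisor $B_*\in|\cO_E(rH-\Sigma_0)|$. Put
$\Sigma=\Sigma_0+B_*$.

We call the divisors $B_{ij}$ and $B_*$ \emph{blocks}. Each block consists of
at least three $T$-orbits, and its sum lies in $V_0$. Working backward from
the last block, we see from our choices that:
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{If $\sum_Oc_O\Sum(O)\in V_0$, where $O$ runs over the
orbits in all blocks and $c_O\in\QQ$, then $c_O$ is constant on each block.}
\end{equation}
In particular, no point of a block lies in $V_0$, and neither does the sum of
two such points. On the other hand, for each of our sheaves $L$, the space
$V_0$ contains the points of $R_L$, the points of the special fibers of
$\pi_L$, and $p+\iota_L(p)$ for every $p\in E$. The $R_i$ are distinct because
their sums are. It follows that the blocks avoid all special fibers, and that
\begin{equation}\label{eq:reduced}
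\Sigma+\sum_{j=1}^3\iota_{L_{ij}}(B_{ij})\quad\text{is reduced for every }i.
\end{equation}

\begin{defn}
We put $W=\Bl_\Sigma Q$. We write $E\subset W$ also for the strict transform
of $E$, and $e_B$ for the exceptional divisor over a subset $B\subset\Sigma$.
\end{defn}

The group $T$ acts on $W$, and $E\sim-K_W$. By \eqref{eq:reduced} and three
applications of Lemma \ref{lem:link}, the surface $W$ is also the blowup of
$Q(L_{i3},L_{i4})$ at a finite $T$-invariant subset of $E$ containing $R_i$.
Let $f_i$ be the class of a fiber of $W\to\PP_{L_{i4}}$. It is pulled back
from the blowup of $Q$ at $B_{i1}+B_{i2}+B_{i3}$, which does not depend on $r$
or $B_*$. Since $H$ is big, we can and do choose $r>3$ so large that
\begin{equation}\label{eq:r}
(r-3)H-2\sum_if_i\quad\text{is effective.}
\end{equation}
Note that $E^2=8-4r<0$.

In the space $P=(\Pic(W)\otimes\QQ)^T$, define
\[
v_i=2f_i-e_{R_i},\qquad A=rH-e_\Sigma=(r-2)H-K_W.
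\]

\begin{lem}\label{lem:reflection}
Each $\sigma_i$ is an automorphism of $W$ commuting with $T$. It acts on $P$
by
\[
\sigma_i^*\xi=\xi+\tfrac12(\xi\cdot v_i)v_i.
\]
\end{lem}

\begin{proof}
View $W$ as a blowup of $Q(L_{i3},L_{i4})$. By Lemma \ref{lem:involution},
$\sigma_i$ is biregular once $R_i$ is blown up, and it fixes all the remaining
centers. So it lifts to $W$.

A basis of $P$ is given by $K_W$, $f_i$ and the exceptional divisors over the
$T$-orbits in this model. The involution sends $e_{R_i}$ to $4f_i-e_{R_i}$ and
fixes the other basis elements. Hence it is an isometry that fixes a
hyperplane and negates $v_i$. Since $v_i^2=-4$, the formula follows.
\end{proof}

\section{The automorphism group}\label{sec:aut}

Let $\Gamma\subset\Aut(W)$ be generated by $\sigma_0,\dots,\sigma_m$. Let
$\Lambda$ be the kernel of the restriction map $P\to\Pic(E)\otimes\QQ$, and
put $A'=A-\sum_iv_i$.

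\begin{lem}\label{lem:kernel}
Let $p_i\in R_i$ and $p_*\in B_*$ be points. Every $\lambda\in\Lambda$
satisfies
\[
\lambda=\sum_i(\lambda\cdot e_{p_i})\,v_i+(\lambda\cdot e_{p_*})\,A'.
\]
Moreover $A\in\Lambda$.
\end{lem}

\begin{proof}
We have $f_i|_E=L_{i4}$, $R_i\in|L_{i4}^2|$ and $\Sigma\in|\cO_E(rH)|$. So the
$v_i$, $A$ and $A'$ lie in $\Lambda$. Since $f_i$ is orthogonal to every
$e_{p_j}$ and to $e_{p_*}$, we have
\[
v_i\cdot e_{p_j}=\delta_{ij},\quad v_i\cdot e_{p_*}=0,\quad
A'\cdot e_{p_j}=0,\quad A'\cdot e_{p_*}=1.
\]
It remains to show that $\dim\Lambda\le m+2$.

Let $P_0\subset P$ be spanned by the two rulings of $Q$, the $e_{R_i}$, and
the $e_B$ for all blocks $B$. Its dimension is $2+4(m+1)+1$. By
\eqref{eq:star}, we have $\Lambda\subset P_0$. Consider the map $P_0\to V$,
$\xi\mapsto\Sum(\xi|_E)$. Its image contains $\Sum(L_0)$, $\Sum(L_1)$ and
\[
\Sum(B_{ij})=14\Sum(L_{ij})+\Sum(L_{i,j-1})-\Sum(L_{i,j+1}).
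\]
So the image contains $V_0$, of dimension $2+3(m+1)$. The kernel, which
contains $\Lambda$, has dimension at most $m+2$.
\end{proof}

The next proof is a reduction of degrees in the style of the
Noether--Castelnuovo theorem.

\begin{prop}\label{prop:aut}
The normalizer of $T$ in $\Aut(W)$ is $\Gamma T$.
\end{prop}

\begin{proof}
Let $g$ normalize $T$. Replace $g$ by an element of $g\Gamma$ for which the
non-negative integer $g^*H\cdot H$ is minimal. Put $\xi=g^*H$, a nef class in
$P$. We have $v_i\cdot H=2f_i\cdot H>0$. Lemma \ref{lem:reflection} and
minimality therefore give $\xi\cdot v_i\ge0$, and so
\begin{equation}\label{eq:pos1}
v_i\cdot(\xi+H)>0\qquad(0\le i\le m).
\end{equation}
The class
\[
A'-H=\Bigl((r-3)H-2\sum_if_i\Bigr)+E+\sum_ie_{R_i}
\]
is effective by \eqref{eq:r}. Hence
\begin{equation}\label{eq:pos2}
A'\cdot(\xi+H)\ge H\cdot(\xi+H)>0.
\end{equation}

As $E^2<0$, the curve $E$ is the only member of $|-K_W|$. Thus $g$ preserves
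$E$, and $g^*$ preserves $\Lambda$. From $A=(r-2)H-K_W$ we get
\[
\xi-H=\frac{g^*A-A}{r-2}\in\Lambda.
\]
By Lemma \ref{lem:kernel}, $\xi-H=\sum_ic_iv_i+cA'$ with
$c_i=\xi\cdot e_{p_i}\ge0$ and $c=\xi\cdot e_{p_*}\ge0$. Now
\[
0=\xi^2-H^2=\sum_ic_i\,v_i\cdot(\xi+H)+c\,A'\cdot(\xi+H).
\]
By \eqref{eq:pos1} and \eqref{eq:pos2}, all the coefficients vanish. So
$g^*H=H$.

It follows that $g$ descends to an automorphism of $Q$ preserving $E$ and
$\Sigma$. Write $g(p)=\pm p+b$ for $p\in E$. Since $g$ permutes the classes
$L_0$ and $L_1$, the image of $b$ in $V$ lies in $V_0$. Then $g(p_*)\in\Sigma$
and $g(p_*)\mp p_*\in V_0$. By \eqref{eq:star}, this is possible only if
$g(p_*)$ is in the $T$-orbit of $p_*$ and $g|_E$ is a translation. Hence
$b\in T$. Finally, an automorphism of $Q$ that fixes $E$ pointwise is the
identity, because $E$ spans the $\PP^3$ containing $Q$. So $g\in T$.
\end{proof}

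Let $S$ be the minimal resolution of $W/T$. It is a smooth projective rational
surface. The map $W\to Q$ is an isomorphism near the twelve points with
non-trivial stabilizer, so $S$ contains the six nodal curves of $Q$. Let
$D\cong E'$ be the image of $E$ in $S$. It is disjoint from the nodal curves,
and $D^2<0$. The group $T$ acts freely in codimension one and preserves the
$2$-form with divisor $-E$. Since the minimal resolution of a node is crepant,
\begin{equation}\label{eq:anti}
K_S+D\sim0.
\end{equation}

\begin{thm}\label{thm:realize}
Every automorphism of $S$ that preserves the union of the six nodal curves is
induced by an element of $\Gamma$. Either it preserves each nodal curve, or it
exchanges $C_a$ and $C'_a$ for every $a$. The automorphisms of the first kind
induce exactly the subgroup $\cM$ of $\Aut(C_1)\times\Aut(C_2)$.
\end{thm}

\begin{proof}
Such an automorphism descends to $W/T$. The complement in $W$ of the twelve
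points is simply connected, so it is the universal \'etale cover of the smooth
locus of $W/T$. The automorphism thus lifts to this complement, and the lift
normalizes $T$. The lift extends to $W$, which is the normalization of $W/T$
in $k(W)$. Proposition \ref{prop:aut} gives the first assertion.

Each $\sigma_i$ exchanges $C_a$ and $C'_a$ for every $a$, by Lemma
\ref{lem:involution}. So the automorphisms of the first kind come from the
words of even length in the $\sigma_i$. By construction, $\sigma_i$ induces
$\kappa\mu_i\colon C_1\times C_2\to C'_1\times C'_2$. Therefore
$\sigma_i\sigma_j$ acts on $C_1\times C_2$ as
$(\kappa\mu_i)^{-1}\kappa\mu_j=\mu_i^{-1}\mu_j$. As $\mu_0=1$, these elements
generate $\cM$.
\end{proof}

\section{Two-dimensional varieties}\label{sec:two}

From now on, $\cM=\cM_G$ is the group of Lemma \ref{lem:mih}, and $S$ is a
fixed surface constructed from it. Put $t_0=\sqrt[3]{2}\in\PP^1(k)$. A fixed
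point of a non-trivial element of $\PGL_2(\QQ)$ has degree at most two over
$\QQ$. Hence $t_0$ has trivial stabilizer in $\FF$.

\begin{defn}
For $t\in\PP^1(k)$, let $Y_t$ be the blowup of $S$ at the two points
$t_0\in C_1$ and $t\in C_2$. Let $\Delta_t\subset Y_t$ be the sum of $D$ and
the strict transforms of the six nodal curves.
\end{defn}

The seven components of $\Delta_t$ are disjoint and have negative
self-intersection.

\begin{prop}\label{prop:pairs}
Every isomorphism of pairs $(Y_t,\Delta_t)\to(Y_{t'},\Delta_{t'})$ is induced
by an element of $\Gamma$. For $w\in\FF$, we have
\[
(Y_{t_0},\Delta_{t_0})\cong(Y_{w(t_0)},\Delta_{w(t_0)})
\quad\Longleftrightarrow\quad w\text{ is trivial in }G.
\]
\end{prop}

\begin{proof}
An isomorphism of pairs preserves $D$, the only non-rational component. Let
$F_1$ and $F_2$ be the exceptional curves of $Y_t\to S$. By \eqref{eq:anti},
the divisor $F_1+F_2$ is the only member of $|K_{Y_t}+D|$. So the isomorphism
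descends to an automorphism $g$ of $S$ that matches the centers of the blowups
and preserves the union of the nodal curves. Theorem \ref{thm:realize} gives
the first assertion.

No center lies on $C_1'$, so $g$ preserves each nodal curve. It acts on
$C_1\times C_2$ by an element $(g_1,g_2)\in\cM_G$. If $t=t_0$ and $t'=w(t_0)$,
then $g_1(t_0)=t_0$ and $g_2(t_0)=w(t_0)$, so $(g_1,g_2)=(1,w)$. Conversely,
if $(1,w)\in\cM_G$, then Theorem \ref{thm:realize} provides an automorphism of
$S$ inducing it, and this lifts to an isomorphism of the pairs. We conclude by
Lemma \ref{lem:mih}.
\end{proof}

\begin{lem}\label{lem:contract}
There is a birational morphism $Y_t\to X_t$ onto a normal projective surface
whose exceptional locus is $\Delta_t$.
\end{lem}

\begin{proof}
On $W$, we have $A\sim(r-2)H+E$, so $|A|$ has no base point outside $E$. Since
$H^1(Q,\cO(r-2,r-2))=0$, the divisor $\Sigma$ is cut out on $E$ by a curve of
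bidegree $(r,r)$. Its strict transform is a member of $|A|$ disjoint from $E$.
Thus $|A|$ has no base point. The class $(r-2)H+E$ is positive on every
irreducible curve other than $E$. So the Stein factorization of the morphism
given by $|A|$ is a $T$-equivariant contraction $W\to\overline W$ of $E$
alone.

Resolve the six nodes of the projective surface $\overline W/T$ and blow up
the two points. The result is a projective surface obtained from $Y_t$ by
contracting $D$. The other components of $\Delta_t$ are disjoint smooth
rational curves of negative self-intersection in its smooth locus. Such curves
can be contracted to give a normal projective surface \cite[Th.\ 2.3]{Art}.
\end{proof}

The surface $X_t$ has one simple elliptic singularity, four nodes, and two
quotient singularities of type $\frac13(1,1)$. All of them are log canonical,
and $Y_t$ is the minimal resolution.

\begin{lem}\label{lem:compute}
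There is an algorithm which, given $t\in\PP^1(k)$, outputs projective
equations for $\Delta_t\subset Y_t$ and for $X_t$.
\end{lem}

\begin{proof}
Blow up $S\times\PP^1$ along the constant section $t_0\in C_1$ and the
diagonal section in $C_2\times\PP^1$. This gives a smooth projective family
over $\PP^1$, with a relative divisor, whose fibers are the pairs
$(Y_t,\Delta_t)$. The proof of Lemma \ref{lem:contract} applies to the generic
fiber. Spreading out the contraction, we get a projective family over a dense
open subset of $\PP^1$ whose fibers are the $X_t$.

Fix equations for these families, and for the finitely many remaining surfaces
$X_t$. This is a finite amount of data, independent of the input, which we
build into the algorithm. The algorithm only has to substitute the value of
$t$.
\end{proof}

In particular, the choices made in Section \ref{sec:surface} need not be
effective.

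\begin{thm}\label{thm:normal}
The halting problem reduces to deciding whether a given normal projective
rational surface with log canonical singularities is isomorphic to $X_{t_0}$.
\end{thm}

\begin{proof}
Given $w\in\FF$, compute $t=w(t_0)$ and equations for $X_t$. By uniqueness of
the minimal resolution and of the normal contraction, $X_t\cong X_{t_0}$ if
and only if $(Y_t,\Delta_t)\cong(Y_{t_0},\Delta_{t_0})$. By Proposition
\ref{prop:pairs}, this holds if and only if $w$ is trivial in $G$.
\end{proof}

\begin{thm}\label{thm:open}
The halting problem reduces to deciding whether a given smooth
quasi-projective rational surface is isomorphic to
$Y_{t_0}\setminus\Delta_{t_0}$.
\end{thm}

\begin{proof}
The surface $Y_t\setminus\Delta_t$ is the complement of a finite set in $X_t$.
An isomorphism $Y_t\setminus\Delta_t\to Y_{t_0}\setminus\Delta_{t_0}$ is thus
a birational map $X_t\dashrightarrow X_{t_0}$ such that neither it nor its
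inverse contracts a curve. Both projections from its graph are finite and
birational, hence isomorphisms by normality. So the open surfaces are
isomorphic if and only if $X_t\cong X_{t_0}$, and we argue as before.
\end{proof}

\begin{rem}
The algorithms of \cite{Yas} work by listing finitely many candidates for the
Hilbert polynomial of the graph of an isomorphism. Each candidate can be
tested \cite[Section 6]{Yas}. By Theorem \ref{thm:normal}, no algorithm
produces such a list for normal rational surfaces, even when one of the two
surfaces is fixed.
\end{rem}

\section{Smooth projective varieties}\label{sec:higher}

In higher dimensions, a projective bundle can record $\Delta_t$ without
creating singularities. Fix $n\ge3$, and put
\[
\cE_t=\cO_{Y_t}^{\oplus(n-2)}\oplus\cO_{Y_t}(\Delta_t),\qquad Z_t=\PP(\cE_t).
\]
This is a smooth projective rational variety of dimension $n$.

\begin{prop}\label{prop:bundle}
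We have $Z_t\cong Z_{t'}$ if and only if
$(Y_t,\Delta_t)\cong(Y_{t'},\Delta_{t'})$.
\end{prop}

\begin{proof}
The ``if'' part is clear. The connected group $\Aut^0(Y_t)$ preserves every
curve of negative self-intersection, hence $\Delta_t$. After extending scalars
it still preserves the curves $F_1$, $F_2$ and the nodal curves; and its
$k$-points are induced by elements of $\Gamma$ by Proposition
\ref{prop:pairs}. These elements act trivially on $P$, which is the pullback
of $\Pic(W/T)\otimes\QQ$. In particular they fix $H$, so they lie in $T$ by
the last paragraph of the proof of Proposition \ref{prop:aut}. Hence
$\Aut^0(Y_t)$ is trivial.

By Blanchard's lemma \cite[Prop.\ 4.2.1]{BSU}, an action of a connected
algebraic group descends along a proper morphism $\pi$ with $\pi_*\cO=\cO$. So
$\Aut^0(Z_t)$ preserves every fiber of $Z_t\to Y_t$. The group $\GL_{n-2}$,
acting on the first summand of $\cE_t$, has a dense orbit in each fiber. Thus
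the fibers are exactly the closures of the $(n-2)$-dimensional orbits of
$\Aut^0(Z_t)$.

An isomorphism $Z_t\to Z_{t'}$ therefore maps fibers to fibers. It descends to
an isomorphism $h\colon Y_t\to Y_{t'}$ with $h^*\cE_{t'}\cong\cE_t\otimes N$
for some invertible sheaf $N$. The indecomposable summands of a vector bundle
on a projective variety are unique up to order \cite{Ati}. Comparing them, we
find that either $h^*\Delta_{t'}\sim\Delta_t$, or $n=3$ and
$h^*\Delta_{t'}\sim-\Delta_t$. The second case is impossible, as both divisors
are effective and non-zero. A sum of disjoint curves of negative
self-intersection is the only member of its linear system, so
$h^*\Delta_{t'}=\Delta_t$.
\end{proof}

\begin{thm}\label{thm:smooth}
For every $n\ge3$, the halting problem reduces to deciding whether a given
smooth projective rational variety of dimension $n$ is isomorphic to
$Z_{t_0}$.
\end{thm}

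\begin{proof}
As in Lemma \ref{lem:compute}, the $Z_t$ are the fibers of a single smooth
projective family over $\PP^1$. So their equations can be computed from $t$.
By Propositions \ref{prop:pairs} and \ref{prop:bundle}, we have
$Z_{w(t_0)}\cong Z_{t_0}$ if and only if $w$ is trivial in $G$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. One case remains.

\begin{problem}\label{prob:surfaces}
Is the isomorphism problem decidable for smooth projective surfaces over
$\Qbar$?
\end{problem}

\begin{rem}
The answer would be negative if every isomorphism between the surfaces $Y_t$
preserved the divisors $\Delta_t$. We have not proved this. The difficulty is
that no positive multiple of $-K_{Y_t}$ is effective, so the anti-canonical
class no longer singles out $D$. We note that Dinh, Oguiso, Yu and Zhou
\cite{DOYZ} recently constructed a smooth complex projective rational surface
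whose automorphism group is discrete and not finitely generated, and asked
whether one exists over $\Qbar$.
\end{rem}

\begin{thebibliography}{DOYZ26}

\bibitem[AL24]{AL} L.~Alp\"oge and B.~Lawrence,
\emph{Conditional algorithmic Mordell}, arXiv:2408.11653.

\bibitem[ACGH85]{ACGH} E.~Arbarello, M.~Cornalba, P.~A.~Griffiths and
J.~Harris, \emph{Geometry of algebraic curves, Vol.\ I}, Springer, 1985.

\bibitem[Art62]{Art} M.~Artin, \emph{Some numerical criteria for
contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962),
485--496.

\bibitem[Ati56]{Ati} M.~F.~Atiyah, \emph{On the Krull--Schmidt theorem with
application to sheaves}, Bull. Soc. Math. France 84 (1956), 307--317.

\bibitem[BGGP05]{BGGP} M.~Baker, E.~Gonz\'alez-Jim\'enez, J.~Gonz\'alez and
B.~Poonen, \emph{Finiteness results for modular curves of genus at least 2},
Amer. J. Math. 127 (2005), 1325--1387.

\bibitem[Bla08]{Bla} J.~Blanc, \emph{On the inertia group of elliptic curves
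in the Cremona group of the plane}, Michigan Math. J. 56 (2008), 315--330.

\bibitem[BSU13]{BSU} M.~Brion, P.~Samuel and V.~Uma, \emph{Lectures on the
structure of algebraic groups and geometric applications}, Hindustan Book
Agency, 2013.

\bibitem[DO19]{DO} T.-C.~Dinh and K.~Oguiso, \emph{A surface with discrete and
nonfinitely generated automorphism group}, Duke Math. J. 168 (2019), 941--966.

\bibitem[DOYZ26]{DOYZ} T.-C.~Dinh, K.~Oguiso, X.~Yu and Q.~Zhou,
\emph{A rational surface with discrete and non-finitely generated automorphism
group}, arXiv:2609.40045.

\bibitem[KC19]{KC} A.~Ya.~Kanel'-Belov and A.~A.~Chilikov, \emph{On the
algorithmic undecidability of the embeddability problem for algebraic
varieties over a field of characteristic zero}, Math. Notes 106 (2019),
299--302.

\bibitem[Les18]{Les} J.~Lesieutre, \emph{A projective variety with discrete,
non-finitely generated automorphism group}, Invent. Math. 212 (2018),
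189--211.

\bibitem[Mih58]{Mih} K.~A.~Mihailova, \emph{The occurrence problem for direct
products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.

\bibitem[Poo11]{Poo11} B.~Poonen, \emph{Automorphisms mapping a point into a
subvariety}, J. Algebraic Geom. 20 (2011), 785--794.

\bibitem[Poo14]{Poo14} B.~Poonen, \emph{Undecidable problems: a sampler}, in
Interpreting G\"odel, Cambridge Univ. Press, 2014, 211--241.

\bibitem[Rot95]{Rot} J.~J.~Rotman, \emph{An introduction to the theory of
groups}, 4th ed., Springer, 1995.

\bibitem[Ser92]{Ser} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and
Bartlett, 1992.

\bibitem[Yas21]{Yas} T.~Yasuda, \emph{The isomorphism problem of projective
schemes and related algorithmic problems}, arXiv:2107.09277.

\end{thebibliography}

\end{document}
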